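# On the singular set of stationary one-dimensional varifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1976 Allard and Almgren proved that a stationary $1$-varifold whose density is bounded away from zero consists of geodesic segments outside a closed set of zero length. We determine the size of this set. In any Riemannian manifold it is countable, and if the density is at least $1$, then its $k$-th derived set, $k\ge1$, contains only points of density at least $k+2$. Conversely, every countable compact set of finite Cantor–Bendixson rank is homeomorphic to the singular set of such a varifold in a planar strip, and every threshold $k+2$ is optimal. The singular set therefore has Hausdorff dimension $0$, although its Minkowski dimension can be $1$. In Euclidean space we also bound the number of vertices of angle at least $\varepsilon$ by a power of $\log(1/\varepsilon)$, with the optimal exponent. The results apply to energy concentration sets of the Ginzburg–Landau equation in dimension three and of Allen–Cahn systems in dimension two.

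## 1. Introduction

How many junctions can a network in equilibrium have, if all we know about its tensions is that they are bounded from below? Such networks arise as limits of variational problems in which the energy per unit length is not quantized. They are described by stationary $1$-varifolds with real multiplicities.

Let $M$ be a smooth Riemannian manifold without boundary, of dimension $n\ge2$. We call a $1$-varifold $V$ in $M$ *admissible* if it is stationary and its density
$$
\Theta(x)=\lim_{r\to0^+}\frac{\|V\|(B_r(x))}{2r}
$$
is at least $1$ for $\|V\|$-almost every $x$. A point of $\operatorname{spt}V$ is *regular* if near it $V$ is a constant multiple of a geodesic arc. The remaining points of the support form the closed *singular set* $S$.

Let us recall the theorem of Allard and Almgren [2]. For an admissible varifold,
$$
\mathcal H^1(S)=0, \tag{1.1}
$$
and each point of the support has a unique tangent cone, made of finitely many weighted rays. If the density takes values in a discrete set, then $S$ is locally finite. They also gave an example with infinite complexity when the density is not discretely valued; see the account in [5, Section 1.1].

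This leaves the size of $S$ open. The bound (1.1) allows a Cantor set of dimension one, and to our knowledge it has not been improved. The difficulty lies at the singular points whose tangent cone is a line. Dimension reduction gives no information on these points, and without integrality the density can take a continuum of values near them.

Our first main result settles the problem. We write $E'$ for the set of limit points of a closed set $E$, and put $E^{(0)}=E$, $E^{(k+1)}=(E^{(k)})'$.

**Theorem A.** *The singular set $S$ of an admissible varifold is countable. More precisely,*
$$
\limsup_{y\to x,\ y\in S\setminus\{x\}}\Theta(y)\le\Theta(x)-1\quad\text{for }x\in S',
\qquad\text{and}\qquad
S^{(k)}\subset\{\Theta\ge k+2\}\quad\text{for }k\ge1 .
$$

In particular, singular points of density less than $3$ are isolated. Our second main result is a converse.

**Theorem B.** *Let $k\ge0$ be an integer, let $K\subset(0,1)$ be compact with $K^{(k+1)}=\emptyset$, and let $\delta>0$. There is an admissible varifold in $(0,1)\times\mathbb R$, with $\Theta<k+2+\delta$ everywhere, whose singular set is mapped homeomorphically onto $K$ by the projection $(t,z)\mapsto t$.*

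Thus none of the thresholds in Theorem A can be raised. Every countable compact metric space embeds in $\mathbb R$, and $K=\{\frac12\}\cup\{\frac12+\frac1{3\log j}:j\ge3\}$ has Minkowski dimension $1$. We obtain the following corollary.

**Corollary 1.1.** *A compact metric space is homeomorphic to the singular set of an admissible varifold if and only if one of its derived sets of finite order is empty. The singular set can have Minkowski dimension $1$, even when $\Theta<3+\delta$.*

Although the singular points can be numerous, few of them can have an appreciable angle. If $v_i$ are the unit directions of the rays of the tangent cone at $y$, put
$$
\alpha(y)=\max_{i,j}|v_i\wedge v_j| .
$$
This vanishes exactly when the tangent cone is a line.

**Theorem C.** *Let $N\ge2$ be an integer and $\Lambda<N+1$. Let $V$ be admissible in $B_1\subset\mathbb R^n$, with $\|V\|(B_r(x))\le2\Lambda r$ whenever $B_r(x)\subset B_1$. Then*
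$$
\#\{y\in B_{1/2}\cap\operatorname{spt}V:\alpha(y)\ge\varepsilon\}\le C(n,N,\Lambda)\,\big(\log(1/\varepsilon)\big)^{N-2}\qquad\text{for }0<\varepsilon\le\tfrac12 . \tag{1.2}
$$
*The exponent $N-2$ is optimal for every $n\ge2$ and $\Lambda\in(N,N+1)$.*

Theorem A is local, and any positive lower density bound can be normalized to $1$. It therefore applies to the following two settings, in which the limit is known to be a stationary $1$-varifold with density locally bounded away from zero.

**Corollary 1.2.** *The following varifolds have at most countably many singular points:*

1. *the concentration varifold of a sequence of solutions of the complex Ginzburg–Landau equation on a $3$-manifold with energy $O(|\log\varepsilon|)$, as in [6] and [15, Theorem 1.1];*
2. *the limit interface of a sequence of bounded-energy solutions of a planar Allen–Cahn system, as in [5, Theorems 2 and 3].*

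Real multiplicities do occur in both settings. In the first, every density in $\{1\}\cup[2,\infty)$ is attained [15].

### 1.1. An outline of the proofs

Near a point $x$, the varifold splits into thin pieces, one for each ray of the tangent cone. We slice the piece belonging to a ray of weight $\theta$ transversally. The densities in a slice add up to at most $\theta+o(1)$. If some slice is a single point, then the part of the network between $x$ and that point has only two terminals, and it must be a geodesic. Otherwise every point shares its slice with another one, and so it has density at most $\theta-1+o(1)$. This proves Theorem A.

For Theorem C we regard the direction of a ray as time. The slices then describe particles which may merge and split, conserving mass and momentum. Their total mutual distance is a convex function of time. While its derivative stays within a fixed factor of a nonzero value, the system consists of two groups which do not meet. This allows an induction on the mass.

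For Theorem B we prescribe the collision times of $k+2$ particles on a line, and find the trajectories by a contraction argument.

### 1.2. Literature: varifolds and geodesic nets

For stationary *integral* $m$-varifolds, the bound $\dim_{\mathcal H}S\le m-1$ was recorded as a conjecture in [9], and a proof in Euclidean space was given in the recent preprint [14]. Theorem A gives this bound for $m=1$ with no integrality assumption.

For integer weights one asks instead for a bound on the number of vertices in terms of the mass. Such bounds were obtained by Frolov, Gorodkov, Korshunov and Nabutovsky [10] on surfaces, and by Bosch [7] near a multiple line in $\mathbb R^n$; see also [8]. For real weights there is no bound of this kind, and Theorem C takes its place. In Lemma 3.2 we control slopes by the flux through a hyperplane, as Bosch does for finite integral networks.

### 1.3. Literature: particle systems

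A divergence-free positive semi-definite matrix-valued measure can be realized as a stationary $1$-varifold; see Huang [11, Theorem B], which builds on a transformation of Ambrosio and Soner [3]. We use this correspondence for the mass–momentum tensor of a particle system, a tensor studied by Serre [16] for hard spheres. The accumulation of collisions in our examples is a form of inelastic collapse [4, 13], with restitution coefficients that vary and may exceed one. Convex functionals and induction on clusters are classical tools for counting elastic collisions [12, 18].

### 1.4. Structure of the paper

Section 2 collects the facts on varifolds that we need. We prove Theorem A in Section 3 and the estimate (1.2) in Section 4. Section 5 contains the proof of Theorem B and the examples for Theorem C.

## 2. Preliminaries

### 2.1. Notations

- A $1$-varifold is a Radon measure on pairs $(y,\tau)$, where $\tau$ is a unit tangent vector at $y$, taken up to sign. It is stationary if $\int\langle\nabla_\tau X,\tau\rangle\,dV=0$ for all compactly supported $C^1$ vector fields $X$.
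- In $\mathbb R^n$ we write $\Theta(V;x,r)=\|V\|(B_r(x))/2r$, and $\Theta(V;x,0)$ for the density.
- We write $\mathcal N_\varepsilon(V,A)$ for the number of points $y\in A\cap\operatorname{spt}V$ with $\alpha(y)\ge\varepsilon$.

### 2.2. Standard facts on varifolds

We use the following results from [1, 17].

**(F1)** The density of an admissible varifold exists everywhere and is upper semi-continuous. Hence it is locally bounded, and at least $1$ on the support. In $\mathbb R^n$ the ratio $\Theta(V;x,r)$ is nondecreasing in $r$. If it is constant on $(0,R)$, then $V$ is a cone in $B_R(x)$.

**(F2)** A sequence of varifolds with locally bounded masses, admissible for smoothly converging metrics, has a subsequence converging to an admissible varifold. The supports converge locally in the Hausdorff sense.

**(F3)** Every blow-up limit at $x\in\operatorname{spt}V$ is an admissible cone. Such a cone is a finite sum of distinct rays $(\theta_i,v_i)$, with weights $\theta_i$ and unit directions $v_i$ satisfying
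$$
\theta_i\ge1,\qquad\sum_i\theta_iv_i=0,\qquad\sum_i\theta_i=2\Theta(x). \tag{2.1}
$$
It follows that $\theta_i\le\Theta(x)$, with strict inequality unless the cone is a line.

**(F4)** A stationary $1$-varifold supported in an open geodesic arc is a constant multiple of that arc.

### 2.3. Moments of the tangent cone

The uniqueness of tangent cones is due to Allard and Almgren. We include a proof because we also need it in a quantitative form.

Use normal coordinates $y$ at $x$. Fix a smooth nonincreasing function $\chi$ which equals $1$ near $0$ and vanishes on $[1,\infty)$. For $f$ smooth and positively $1$-homogeneous on $\mathbb R^n\setminus\{0\}$, put
$$
\Phi_f(r)=-\frac1r\int\chi'(|y|/r)\,d|y|(\tau)\,df(\tau)\,dV,\qquad\Phi=\Phi_{|\cdot|}.
$$
For a Euclidean cone, $\Phi_f\equiv\sum_i\theta_if(v_i)$. These numbers determine the cone.

**Lemma 2.1.** *For small $r$ and $0<s<r$,*
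$$
|\Phi_f(r)-\Phi_f(s)|\le C_f\big(\Phi(r)-\Phi(s)+Cr^2\big).
$$
*In Euclidean space this holds with $C=0$ whenever $\overline B_r$ lies in the domain. In particular, the tangent cone at $x$ is unique.*

*Proof.* Let $\psi=\chi(|y|/r)-\chi(|y|/s)\ge0$. Testing with $X=\psi\nabla f$ gives
$$
\Phi_f(r)-\Phi_f(s)=\int\psi\,\nabla^2f(\tau,\tau)\,dV .
$$
The Euclidean Hessian of $f$ annihilates the radial direction, so it lies between $\pm C_f$ times the Euclidean Hessian of $|y|$. The Christoffel symbols are $O(|y|)$. Hence $|\nabla^2f(\tau,\tau)|\le C_f(\nabla^2|y|(\tau,\tau)+C|y|)$, and the inequality follows from $\|V\|(B_r)\le Cr$.

By (F3), $\Phi(r)\to2\Theta(x)$ as $r\to0$. Thus every $\Phi_f(r)$ has a limit, and all tangent cones at $x$ coincide. ∎

We call the rays of the tangent cone at $x$ the *rays at $x$*. For a ray $(\theta,v)$ we use orthonormal coordinates $(t,z)\in\mathbb R\times\mathbb R^{n-1}$ with $v=\partial_t$, and define its *sector*
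$$
\Sigma=\{t>0,\ |z|<bt\}.
$$
Here $b\in(0,\frac14]$ is so small that the closed sectors of different rays meet only at the origin. By (F2), the sectors cover $\operatorname{spt}V\setminus\{x\}$ near $x$, and $|z|=o(t)$ on $\operatorname{spt}V\cap\Sigma$ as $t\to0$.

## 3. Density drop and countability

In this section we prove Theorem A. It rests on two lemmas, one on networks with two terminals and one on slices of a thin network.

### 3.1. Networks with two terminals

Write $r_p=\operatorname{dist}(p,\cdot)$. Call a geodesic ball $B$ *small* if it is strongly convex and, for each $p\in B$, the function $r_p$ is smooth on $B\setminus\{p\}$ with nonnegative Hessian whose kernel is spanned by $\nabla r_p$. Every point is the center of a small ball. The next lemma is a form of the convex hull property.

**Lemma 3.1.** *Let $B$ be a small ball and $p,q\in B$, possibly equal. If a $1$-varifold $W$ has compact support in $B$ and is stationary in $B\setminus\{p,q\}$, then it is supported in the geodesic segment $[p,q]$.*

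*Proof.* The function $f=r_p+r_q$ is convex on $B$ and attains its minimum $f_0$ exactly on $[p,q]$. Let $\delta>0$. Take a smooth function $F$ which vanishes on $(-\infty,f_0+\delta]$ and has $F',F''>0$ elsewhere. The field $\nabla(F\circ f)$ vanishes near $p$ and $q$, so
$$
\int\big(F''(f)\,df(\tau)^2+F'(f)\,\nabla^2f(\tau,\tau)\big)\,dW=0 .
$$
Both terms are nonnegative. Hence, at $W$-almost every $(y,\tau)$ with $f(y)>f_0+\delta$, the vector $\tau$ is parallel to both $\nabla r_p$ and $\nabla r_q$, and $df(\tau)=0$. This forces $\nabla f(y)=0$, which is impossible away from the minimum of a convex function. Thus $\|W\|(\{f>f_0+\delta\})=0$ for every $\delta>0$. ∎

### 3.2. Slices of a thin network

Let $Q=\{\frac12<t<\frac32,\ |z|<1\}$.

**Lemma 3.2.** *Let $g_j$ be metrics converging smoothly on $\overline Q$ to the Euclidean metric. Let $W_j$ be admissible in $(Q,g_j)$, supported in $\{|z|\le\frac12\}$, and converging to the $t$-axis with weight $\theta$. Put $Z_j=\operatorname{spt}W_j\cap\{t=1\}$. Then, as $j\to\infty$:*

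1. *$|dz(v)|=o(1)$ and $|dt(v)|=1+o(1)$, uniformly over the directions $v$ of all rays at all points of $Z_j$;*
2. *$\sum_{y\in Z_j}\Theta(y)\le\theta+o(1)$.*

*Proof.* Fix $\zeta=\zeta(t)\in C_c^\infty(\frac12,\frac32)$ with $\zeta\ge0$, $\zeta(1)=1$ and $\int|\zeta'|\,dt=2$. Let $f$ be one of the coordinate functions and $c\in\mathbb R$. We claim that
$$
\sum_{y\in Z_j,\ f(y)=c}\ \ \sum_{\text{rays at }y}\theta_i|df(v_i)|\le E_j(f):=\int\big(|d\zeta(\tau)|\,|df(\tau)|+\zeta\,|\nabla^2f(\tau,\tau)|\big)\,dW_j. \tag{3.1}
$$

Let $\Psi$ be smooth, odd and nondecreasing, with $\Psi=1$ on $[1,\infty)$. Testing with $\zeta\,\Psi((f-c)/h)\nabla f$ gives
$$
\frac1h\int\zeta\,\Psi'\Big(\frac{f-c}h\Big)\,df(\tau)^2\,dW_j\le E_j(f).
$$
Choose finitely many points $y\in Z_j$ with $f(y)=c$, and restrict the integral to the balls $B_{Rh}(y)$. These are disjoint for small $h$. As $h\to0$, the contribution of $B_{Rh}(y)$ tends to
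$$
\sum_i\theta_i\int_0^R\Psi'\big(u\,df(v_i)\big)\,df(v_i)^2\,du .
$$
As $R\to\infty$ this tends to $\sum_i\theta_i|df(v_i)|$, which proves (3.1).

By the convergence of $W_j$ and $g_j$, we have $E_j(z_l)\to0$ for each $l$, and $E_j(t)\to2\theta$. Since $\theta_i\ge1$, taking $f=z_l$ and $c=z_l(y)$ in (3.1) proves (1). Taking $f=t$ and $c=1$, and using (1) and (2.1), proves (2). ∎

### 3.3. Proof of Theorem A

Fix $x\in\operatorname{spt}V$ and a ray $(\theta,v)$ at $x$, with sector $\Sigma$. For small $\rho>0$ let
$$
Z_\rho=\operatorname{spt}V\cap\Sigma\cap\{t=\rho\}.
$$
Apply Lemma 3.2 to the dilations of $V\llcorner\Sigma$ by the factor $1/\rho$. As $\rho\to0$,
$$
\sum_{y\in Z_\rho}\Theta(y)\le\theta+o(1),\qquad|dt(w)|=1+o(1)\ \text{ for every ray direction $w$ at a point of }Z_\rho . \tag{3.2}
$$

Call the ray *simple* if, near $x$, the varifold $V\llcorner\Sigma$ is $\theta$ times the geodesic issuing from $x$ in direction $v$. Suppose that $Z_\rho$ has at most one point for some small $\rho$. Then $V\llcorner(\Sigma\cap\{t<\rho\})$ has compact support in a small ball and is stationary away from $\{x\}\cup Z_\rho$. By Lemma 3.1 and (F4), the ray is simple.

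Consequently, if the ray is not simple, then $Z_\rho$ has at least two points for all small $\rho$. Each of them has density at least $1$, so (3.2) gives
$$
\theta\ge2,\qquad\Theta(y)\le\theta-1+o(1)\quad\text{for all }y\in Z_\rho . \tag{3.3}
$$

Now let $x\in S'$. Singular points near $x$ lie in the sectors of rays that are not simple. Since $\theta\le\Theta(x)$, the first assertion of the theorem follows from (3.3).

We next show that
$$
\Theta(y)\ge2-o(1)\qquad\text{for }y\in Z_\rho\cap S . \tag{3.4}
$$
If some ray at $y$ is not simple, then $\Theta(y)\ge2$, by the first part of (3.3) applied at $y$. Otherwise there are at least three rays at $y$, because two simple rays would make $y$ regular by (2.1). Then $dt$ has the same sign on two of the directions $w_i$, say positive. By (2.1) and (3.2),
$$
2\Theta(y)=(1+o(1))\sum_i\theta_i|dt(w_i)|=(2+o(1))\sum_{dt(w_i)>0}\theta_i\,dt(w_i)\ge4-o(1).
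$$
This proves (3.4).

Together, (3.3) and (3.4) show that $\Theta(x)\ge3$ for $x\in S'$. A point of $S^{(k+1)}$ is a limit of other points of $S^{(k)}$, so the first assertion gives $S^{(k)}\subset\{\Theta\ge k+2\}$ by induction on $k\ge1$.

Since $\Theta$ is finite everywhere, $S=\bigcup_{k\ge0}(S^{(k)}\setminus S^{(k+1)})$. Each set in this union is discrete, and hence $S$ is countable. ∎

As $\|V\|$ has no atoms, it follows that $V$ is a countable sum of weighted geodesic arcs.

## 4. Counting the vertices

In this section we work in $\mathbb R^n$ and prove (1.2). We first treat networks that stay close to one direction, and then reduce the general case to these by compactness.

### 4.1. Bundles

Fix $a\in[\frac12,1]$. For a ray $(\theta_i,v_i)$ with $dt(v_i)\ne0$, define its *mass* and *slope* by
$$
m_i=\theta_i|dt(v_i)|,\qquad P_i=\frac{dz(v_i)}{dt(v_i)} .
$$
Call the ray *outgoing* if $dt(v_i)>0$, and *incoming* otherwise.

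A *bundle* over an open interval $I$ is a nonzero admissible varifold $W$ in $I\times\mathbb R^{n-1}$ with two properties. Its support is compact over compact subintervals, and every ray at every point has $dt(v_i)\neq0$, $m_i\ge a$ and $|P_i|\le1$.

At each point $y$ of a bundle, (2.1) reads
$$
\sum_{\rm out}m_i=\sum_{\rm in}m_i=:m(y),\qquad\sum_{\rm out}m_iP_i=\sum_{\rm in}m_iP_i . \tag{4.1}
$$
Note that $a\le m(y)\le\Theta(y)$. No ray is tangent to a slice $\{t=\text{const}\}$, so each slice of the support is discrete and compact, hence finite. We put
$$
\mu_t=\sum_{y\in\operatorname{spt}W,\ t(y)=t}m(y)\,\delta_{z(y)} .
$$

**Lemma 4.1.** *For a bundle $W$ the following hold.*

1. *The total mass $m$ of $\mu_t$ is independent of $t$. We call it the mass of $W$.*
2. *Fix $t\in I$. As $h\to0^+$, the measure $\mu_{t+h}$ is a sum of pieces, one for each outgoing ray at each point $y$ of the slice at time $t$. The piece has mass $m_i$ and lies within $o(h)$ of $z(y)+hP_i$. The same holds for $\mu_{t-h}$, with incoming rays and the points $z(y)-hP_i$.*
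3. *For every convex $f:\mathbb R^n\to\mathbb R$, the function $t\mapsto\int f(t,z)\,d\mu_t(z)$ is convex.*

*Proof.* Testing with $\varphi(t)\partial_t$ shows that the push-forward of $dt(\tau)^2\,dW$ under $t$ is a constant multiple $\kappa(W)$ of Lebesgue measure.

Fix a time $t_0$. For small $h_0$, the part of $W$ over $(t_0,t_0+h_0)$ lies in disjoint thin sectors about the outgoing rays of the slice at $t_0$. The part $W_i$ in each sector is again a bundle, and blowing up at its vertex gives $\kappa(W_i)=m_i$. Hence $\kappa(W)=\mu_{t_0}(\mathbb R^{n-1})$, which proves (1). Applying (1) to each $W_i$, and arguing in the same way for incoming rays, proves (2).

For (3) we may assume that $f$ is smooth. By Theorem A, $W$ is a countable sum of segments, so the measure $dt(\tau)^2\,dW$ projects to $d\mu_t\,dt$. Testing with $\varphi(t)\nabla f-\varphi'(t)f\,\partial_t$ gives
$$
\int\varphi''(t)\int f\,d\mu_t\,dt=\int\varphi\,\nabla^2f(\tau,\tau)\,dW\ge0\qquad\text{for }0\le\varphi\in C_c^\infty(I).
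$$
The function in (3) is continuous by (2), so it is convex. ∎

### 4.2. The estimate for bundles

**Proposition 4.2.** *Let $N\ge2$. A bundle of mass $m<(N+1)a$ has at most $C(n,N)(\log(1/\varepsilon))^{N-2}$ points with $\alpha\ge\varepsilon$, for $0<\varepsilon\le\frac12$.*

*Proof.* Let $\xi$ be one of the coordinates of $z$, and let $p_i$ be the corresponding component of $P_i$. Put $\sigma(y)=\max_{i,j}|p_i-p_j|$, the maximum being over all rays at $y$. Since $|v_i\wedge v_j|\le|P_i-P_j|$, it suffices to prove the bound for the points with $\sigma\ge\varepsilon$. Each slice has at most $N$ points.

*Step 1: convex functions of time.* Let $F(t,c)=\mu_t(\{\xi\le c\})$. For $B\in C^2[0,m]$ with $B(0)=B(m)=0$, define
$$
G_B(t)=\int_{\mathbb R}B(F(t,c))\,dc .
$$
For $s\in[0,m]$ let
$$
U_s(t)=\int_{\mathbb R}\min\{(m-s)F,\ s(m-F)\}\,dc=\min_{c\in\mathbb R}\int\big(s(\xi-c)_++(m-s)(c-\xi)_+\big)\,d\mu_t .
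$$
The two expressions agree because the last integral equals $\int_{-\infty}^c(m-s)F+\int_c^\infty s(m-F)$, and $F(t,\cdot)$ is nondecreasing.

The function $U_s$ is convex. Indeed, given two times, let $c(t)$ be the affine function which takes a minimizing value at both of them, and apply Lemma 4.1(3). The Green function of $[0,m]$ gives
$$
G_B=-\frac1m\int_0^mB''(s)\,U_s\,ds .
$$
Let $B_0(s)=s(m-s)$ and $D=G_{B_0}$. We conclude that $D$ is convex, and that
$$
\tfrac12\|B''\|_\infty\,D\pm G_B\quad\text{are convex.} \tag{4.2}
$$

*Step 2: vertices are kinks of $D$.* We have
$$
D(t)=\frac12\iint|\xi(z)-\xi(z')|\,d\mu_t(z)\,d\mu_t(z').
$$
Compute the one-sided derivatives by Lemma 4.1(2). They are bounded in absolute value by $m^2$. By (4.1), pairs of points with different values of $\xi$ contribute equally to the left and right derivatives. Therefore
$$
D'(t+)-D'(t-)=\sum m_im_j|p_i-p_j|.
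$$
The sum runs over unordered pairs of rays which are both outgoing or both incoming, and whose base points in the slice have the same value of $\xi$. At a point $y$, the incoming and outgoing $p_i$ have the same weighted mean. So $\sigma(y)$ is at most the sum of their two ranges, and
$$
D'(t+)-D'(t-)\ge a^2\sigma(y)\qquad\text{for every $y$ in the slice at time }t. \tag{4.3}
$$

*Step 3: splitting.* We claim that there is $\eta=\eta(N)>0$ with the following property. Suppose that on an open interval $J$ the derivative $D'$ has constant sign and $w\le|D'|\le(1+\eta)w$ almost everywhere, for some $w>0$. Then over $J$ the bundle is the sum of two bundles with disjoint supports and masses less than $Na$.

Use a smooth partition of unity to write $B_0=B_1+\dots+B_L$, where each $B_l\ge0$ is supported in an interval of length less than $a$. We can arrange that $L$ and $C_1=\frac12\max_l\|B_l''\|_\infty$ are bounded in terms of $N$. Choose $\eta$ so that $C_1L\eta\le\frac12$.

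Since $D=\sum_lG_{B_l}$, at some point of $J$ one of the derivatives $G_{B_l}'$ has absolute value at least $w/L$. By (4.2), its oscillation on $J$ is at most $C_1\eta w\le w/2L$. Thus $G_{B_l}$ is strictly monotone on $J$. Being nonnegative, it is positive on $J$.

It follows that for each $t\in J$, the step function $F(t,\cdot)$ takes a value $s(t)\in(0,m)$ at which $B_l$ is positive. This value is unique, because distinct values of $F(t,\cdot)$ differ by at least $a$.

Given $t_0\in J$, choose $c$ in the interior of the interval where $F(t_0,\cdot)=s(t_0)$. By Lemma 4.1(2), for $t$ near $t_0$ the support misses $\{\xi=c\}$ and $F(t,c)=s(t_0)$. Hence $s(t)$ equals a constant $s$ on $J$. Moreover, the set of points with $F(t(y),\xi(y))\le s$ is open and closed in the support over $J$. This splits the bundle into two bundles, of masses $s$ and $m-s$. Both masses are at least $a$, and so both are less than $Na$.

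*Step 4: induction on $N$.* Let $N=2$ and $\sigma(y)>0$. By (4.1) there are at least two rays on one side of $y$, so $m(y)\ge2a$. Since $m<3a$, the point $y$ is alone in its slice. Then $D$ vanishes at that time, and it has a kink there by (4.3). A nonnegative convex function has at most two kinks in its zero set. This proves the case $N=2$.

Let $N\ge3$. Put $w_l=(1+\eta)^la^2\varepsilon/4$ for $0\le l\le l_*$, where $l_*\le C(N)\log(1/\varepsilon)$ is the first index with $w_{l_*}>m^2$. Cut $I$ at the times where the monotone function $D'$ crosses one of the levels $\pm w_l$. There are at most $2l_*+2$ cuts, and each contributes at most $N$ points.

On each remaining interval, either $|D'|\le w_0$ or Step 3 applies. In the first case there is no point with $\sigma\ge\varepsilon$, by (4.3). In the second case the inductive hypothesis bounds the number of such points by $C(\log(1/\varepsilon))^{N-3}$. Summing over the intervals finishes the proof. ∎

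### 4.3. Annuli close to a cone

Fix a metric for the weak* convergence of varifolds in $B_2$. Write $\ell(\varepsilon)=(\log(1/\varepsilon))^{N-2}$.

**Lemma 4.3.** *Let $\mathbf C$ be an admissible cone with density $d<N+1$ at the origin. There is $\eta>0$ with the following property. Let $V$ be admissible in $B_2$ and $\eta$-close to $\mathbf C$, and suppose that for some $s\in[0,\eta]$,*
$$
d-\eta\le\Theta(V;0,s)\le\Theta(V;0,2)\le d+\eta .
$$
*Then $\mathcal N_\varepsilon\big(V,\{s/\eta<|y|<\frac12\}\big)\le C(n,N)\,\ell(\varepsilon)$ for $0<\varepsilon\le\frac12$.*

*Proof.* Choose $a\in[\frac12,1)$ with $d<(N+1)a$. Let $V_j,s_j$ satisfy the hypotheses with $\eta_j\to0$. It suffices to prove the conclusion for large $j$.

We claim that for any positive numbers $r_j\in[s_j/(2\eta_j),1]$, the dilations $r_j^{-1}V_j$ converge to $\mathbf C$ in $B_2$. Since $s_j/r_j\to0$, a subsequential limit has mass ratio $d$ at all scales about $0$. It is therefore a cone $\mathbf C'$ of density $d$. For $V_j$, both $\Phi(1)$ and $\Phi(r_j)$ tend to $2d$. By Lemma 2.1, $\Phi_f(1)-\Phi_f(r_j)\to0$ for every $f$. Thus $\mathbf C'=\mathbf C$, as claimed.

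The sequence $r_j$ was arbitrary, so (F2) and Lemma 3.2 apply uniformly at all these scales. For large $j$, the sectors of $\mathbf C$ therefore cover the support of $V_j$ in the annulus. In each sector, the part of $V_j$ over $s_j/(2\eta_j)<t<1$ is a bundle of mass at most $d+o(1)<(N+1)a$. There are at most $2d$ sectors, and Proposition 4.2 applies to each. ∎

### 4.4. Proof of the estimate (1.2)

Fix $n$ and $N$. Call $\Lambda$ *good* if (1.2) holds, with some constant, for all varifolds obeying the mass bound with this $\Lambda$. Every $\Lambda<1$ is good, since then $V=0$. Let $d$ be the supremum of the good numbers, and suppose that $d<N+1$. Then there are admissible $V_j$ in $B_1$, with all mass ratios at most $d+1/j$, and numbers $\varepsilon_j\in(0,\frac12]$ such that
$$
\mathcal N_{\varepsilon_j}(V_j,B_{1/2})\ge j\,\ell(\varepsilon_j).
$$
Passing to a subsequence, $V_j\to V$, and all mass ratios of $V$ are at most $d$. We show that each $x\in\overline B_{1/2}$ has a neighborhood $A$ with $\mathcal N_\varepsilon(V_j,A)\le C\ell(\varepsilon)$ for all large $j$ and all $\varepsilon$. By compactness this is a contradiction.

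Suppose first that $\Theta(V;x,0)<d$. By monotonicity, there are $d'<d$ and a ball about $x$ in which all mass ratios of $V_j$ are at most $d'$ for large $j$. Since $d'$ is good, we are done.

Otherwise $V$ is a cone $\mathbf C$ of density $d$ near $x$, by (F1). After a fixed translation and dilation, we may assume that $x=0$ and $V=\mathbf C$ in $B_4$.

If $\mathbf C$ is a line, take it as the $t$-axis and choose $a\in[\frac12,1)$ with $d<(N+1)a$. Apply (F2) and Lemma 3.2 to translates of $V_j$ along the axis. For large $j$, the part of $V_j$ in $\{|t|<1,|z|<1\}$ is then a bundle of mass less than $(N+1)a$, and Proposition 4.2 applies.

If $\mathbf C$ is not a line, all its weights are less than $d$. Take $\eta$ from Lemma 4.3, and decrease it so that all weights are less than $d-\eta$. Let
$$
s_j=\inf\{s\in(0,1]:\Theta(V_j;y,s)\ge d-\eta\ \text{ for some }y\in\overline B_1\}.
$$
Then $s_j\to0$. By monotonicity and compactness we can choose $x_j\in\overline B_1$ with $\Theta(V_j;x_j,2s_j)\ge d-\eta$, also when $s_j=0$. Any limit of the points $x_j$ has density at least $d-\eta$ in $\mathbf C$, so $x_j\to0$.

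Lemma 4.3, centered at $x_j$, now bounds the number of vertices in $B_{1/2}(x_j)\setminus\overline B_{2s_j/\eta}(x_j)$. If $s_j=0$, only the point $x_j$ remains. If $s_j>0$, cover $\overline B_{2s_j/\eta}(x_j)$ by $C(n,\eta)$ balls of radius $s_j/4$ centered in it. In the doubled balls all mass ratios are less than $d-\eta$, which is good. Hence $\mathcal N_\varepsilon(V_j,B_{1/4})\le C\ell(\varepsilon)$ for large $j$. ∎

## 5. Varifolds with prescribed singular sets

In this section we prove Theorem B and the optimality statement of Theorem C.

### 5.1. Particles with prescribed contacts

Let $N\ge2$, and let $K_1,\dots,K_{N-1}$ be compact subsets of $(0,1)$. We look for $N$ ordered particles on a line such that particles $i$ and $i+1$ touch at the times in $K_i$, and interact only at those times.

**Lemma 5.1.** *There are convex Lipschitz functions $u_1,\dots,u_{N-1}$ on $[0,1]$ such that, with $u_0=u_N=0$:*

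1. *$u_i(0)=u_i(1)=i(N-i)$, and $u_i$ is affine on each component of $(0,1)\setminus K_i$;*
2. *the function $w_i=2u_i-u_{i-1}-u_{i+1}$ is nonnegative and vanishes on $K_i$.*

*Proof.* Consider the tuples of continuous convex functions with the boundary values in (1). They form a complete metric space for the norm $\max_i\|u_i\|_\infty/\sin(\pi i/N)$.

Let $(Tu)_i$ equal $\frac12(u_{i-1}+u_{i+1})$ on $K_i$, equal $i(N-i)$ at $0$ and $1$, and be affine on the remaining intervals. The convex function $\frac12(u_{i-1}+u_{i+1})$ has the smaller boundary value $i(N-i)-1$. Hence $(Tu)_i$ is convex and lies above it. The map $T$ is a contraction with constant $\cos(\pi/N)$, and its fixed point satisfies (1) and (2). The fixed point is Lipschitz because it is convex and affine near $0$ and $1$. ∎

Let $\lambda_i=u_i''$. This is a nonnegative measure carried by $K_i$, and $\lambda_0=\lambda_N=0$. For $1\le i\le N$ and a small $\beta>0$, put
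$$
y_i=u_{i-1}-u_i,\qquad\gamma_i(t)=(t,\beta y_i(t)).
$$
Then $y_{i+1}-y_i=w_i\ge0$ and $y_i''=\lambda_{i-1}-\lambda_i$.

We realize the mass–momentum tensor $\sum_i\gamma_i'\otimes\gamma_i'\,dt$ as a varifold, as in [11]. That is, we let $V$ be the sum of the curves $\gamma_i$, with multiplicities $|\gamma_i'|\ge1$. For a field $X=(X^1,X^2)$ with compact support in $(0,1)\times\mathbb R$,
$$
\int\langle\nabla_\tau X,\tau\rangle\,dV=\sum_{i=1}^N\int_0^1\gamma_i'\cdot(X\circ\gamma_i)'\,dt=-\beta\sum_{i=1}^{N-1}\int\big(X^2\circ\gamma_{i+1}-X^2\circ\gamma_i\big)\,d\lambda_i=0,
$$
because $\gamma_{i+1}=\gamma_i$ on $K_i$. Thus $V$ is admissible. For every ball,
$$
\|V\|(B_r(x))\le2rN\big(1+\beta^2\max_i\|y_i'\|_\infty^2\big). \tag{5.1}
$$

**Lemma 5.2.** *Every singular point of $V$ has the form $\gamma_i(t)$ with $t\in K_i$. Conversely, $\gamma_i(t)$ is singular for every $t\in\operatorname{spt}\lambda_i$, and $\alpha(\gamma_i(t))\ge c\,\lambda_i(\{t\})$ with $c>0$ independent of $i$ and $t$.*

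*Proof.* Let $\gamma_j,\dots,\gamma_{j'}$ be the curves through a given point at time $t$. Near $t$ we have $\lambda_{j-1}=\lambda_{j'}=0$, since the corresponding gaps are positive or absent. If $t\notin K_i$ for all $j\le i<j'$, then $y_j,\dots,y_{j'}$ are affine near $t$. They are ordered and agree at $t$, so they coincide near $t$ and the point is regular.

For $j\le i\le j'$ we have $\lambda_i=-(y_j+\dots+y_i)''$ near $t$. At a regular point these functions are affine, so $t\notin\operatorname{spt}\lambda_i$. In general, one of their derivatives jumps at $t$ by at least $\lambda_i(\{t\})/N$ in absolute value. Both one-sided tangents of that curve are rays of the tangent cone, and the slopes are bounded. This gives the bound on $\alpha$. ∎

It remains to choose the sets $K_i$ so that every prescribed contact is singular. The following lemma shows how one collision forces others.

**Lemma 5.3.** *Let $(a,b)$ be a component of $(0,1)\setminus K_i$.*

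1. *If $a=0$, or $b=1$, or one of $\lambda_{i\pm1}$ has an atom in $(a,b)$, then $w_i>0$ on $(a,b)$.*
2. *If $w_i>0$ on $(a,b)$, then each endpoint which lies in $(0,1)$ is an atom of $\lambda_i$.*
3. *If $b<1$ and $s\in(a,b)$, then $\lambda_i(\{b\})\ge\dfrac{s-a}{2(b-a)}\,\lambda_{i\pm1}(\{s\})$.*

*Proof.* We have $w_i''=2\lambda_i-\lambda_{i-1}-\lambda_{i+1}$. So $w_i$ is concave and nonnegative on $(a,b)$. Together with $w_i(0)=w_i(1)=2$, this proves (1).

If $b<1$, then $w_i(b)=0$ and $w_i'(b+)\ge0$. Hence $2\lambda_i(\{b\})\ge-w_i'(b-)$. The right side is positive if $w_i>0$ on $(a,b)$. By comparison with the Green function of $(a,b)$, it is also at least $\frac{s-a}{b-a}\lambda_{i\pm1}(\{s\})$. The left endpoint is treated in the same way. ∎

### 5.2. Labelling a countable set

Let $J$ be an open interval, and let $L\subset J$ be relatively closed with $L^{(q)}=\emptyset$, derived sets being taken in $J$. We define a *$q$-labelling* of $(J,L)$ by recursion on $q$. It assigns to each point of $L$ a nonempty interval of integers in $\{1,\dots,q+1\}$.

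For $q=0$ the set $L$ is empty. For $q\ge1$ we proceed as follows.

- If $q\ge2$, let $D=L^{(q-1)}$. If $q=1$, let $D$ consist of every second point of the discrete set $L$, with $D=\emptyset$ when $L$ is a single point. The points of $D$ receive the labels $\{1,\dots,q\}$.
- In each component $J'$ of $J\setminus D$ which meets $L$, choose an isolated point $s$ of $L$. We call it a *seed*. It receives the single label $q+1$.
- The other points of $L\cap J'$ receive a $(q-1)$-labelling of $(J',(L\cap J')\setminus\{s\})$.

Both $D$ and the set of seeds are locally finite in $J$. By induction, the points carrying any given label form a relatively closed subset of $J$.

**Lemma 5.4.** *Let $q+1\le N-1$. Suppose that for each $i\le q+1$ the endpoints of $J$ belong to $K_i\cup\{0,1\}$, and $K_i\cap J$ is the set of points with label $i$ in a $q$-labelling of $(J,L)$. If $w_{q+1}>0$ on some component of $J\setminus K_{q+1}$, then $L\subset\bigcup_i\operatorname{spt}\lambda_i$.*

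*Proof.* We use induction on $q$, and may assume that $q\ge1$ and $L\ne\emptyset$. The set $K_{q+1}\cap J$ of seeds is nonempty and locally finite. By Lemma 5.3(2), some seed is an atom of $\lambda_{q+1}$.

Let $s$ be any seed which is an atom, and let $J'$ be the component of $J\setminus D$ containing it. The component $(a,b)$ of $(0,1)\setminus K_q$ containing $s$ lies in $J'$, and $w_q>0$ on it by Lemma 5.3(1). This has two consequences.

First, the inductive hypothesis applies to $J'$, so $L\cap J'\subset\bigcup_i\operatorname{spt}\lambda_i$.

Second, suppose that there is a next seed $\tilde s$ to the right of $s$. Then $b\in(s,\tilde s)$, and $b$ is an atom of $\lambda_q$. Applying Lemma 5.3 on $(s,\tilde s)$ shows that $\tilde s$ is an atom of $\lambda_{q+1}$. The same holds to the left.

Hence all seeds are atoms, and $L\setminus D\subset\bigcup_i\operatorname{spt}\lambda_i$. If $q\ge2$, each point of $D$ is a limit of points of $L\setminus D$. If $q=1$, each point of $D$ is an endpoint of one of the intervals $(a,b)=J'$ above, and so it is an atom of $\lambda_1$. ∎

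### 5.3. Proof of Theorem B

Decreasing $k$ if necessary, we may assume that $K^{(k)}$ is nonempty. It is then finite. Cut $K$, at points outside $K$, into finitely many compact pieces, each containing exactly one point of $K^{(k)}$. The varifolds constructed for these pieces have bounded supports, so we can make them disjoint by vertical translations. We may therefore assume that $K^{(k)}=\{t_*\}$.

Let $N=k+2$. Give $t_*$ all the labels $1,\dots,k+1$, and choose $k$-labellings of the parts of $K$ in $(0,t_*)$ and $(t_*,1)$. Let $K_i$ be the compact set of points with label $i$, and let $V$ be the varifold of Section 5.1. By (5.1), $\Theta<k+2+\delta$ if $\beta$ is small.

By Lemma 5.3(1), $w_{k+1}$ is positive on the components of $(0,1)\setminus K_{k+1}$ adjacent to $0$ and to $1$. Lemma 5.4 then gives $K\setminus\{t_*\}\subset\bigcup_i\operatorname{spt}\lambda_i$. The point $t_*$ also belongs to this closed set. Indeed, it is a limit point of $K$ if $k\ge1$, and an atom of $\lambda_1$ if $k=0$.

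By Lemma 5.2, the singular set $S$ is compact and projects onto $K$. The labels of each $t\in K$ form an interval of integers, so all the points $\gamma_i(t)$ with $t\in K_i$ coincide. The projection $S\to K$ is thus a continuous bijection of compact sets, and hence a homeomorphism. ∎

### 5.4. Optimality of the exponent in Theorem C

For $N=2$ the exponent is zero, and two crossing lines show that it is optimal. Let $k=N-2\ge1$.

Define sets $L_q\subset(0,1)$ recursively, starting with $L_0=\emptyset$. For $l\ge0$, let $J_l=(1-2^{-l},1-2^{-l-1})$, and let $s_l$ be its midpoint. The set $L_q$ consists of the right endpoints of the intervals $J_l$, the points $s_l$, and an increasing affine copy of $L_{q-1}$ in the right half of each $J_l$. It has a $q$-labelling in which $D$ is the set of right endpoints, the seeds are the $s_l$, and the copies are labelled recursively.

Let $K$ be the image of $L_k\cup\{1\}$ under $t\mapsto(1+t)/4$. Construct $V$ as in Section 5.3, with this labelling. For small $\beta$, all mass ratios are at most $\Lambda$ by (5.1), and $S$ lies in the ball of radius $\frac14$ about $(\frac12,0)$. After a translation and a dilation by $2$, the varifold is therefore as in Theorem C.

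Consider any copy of $L_q$ in the construction, with $1\le q\le k$, and keep the names $J_l$ and $s_l$ for the images of these objects. Let $b_l$ be the first point of $K_q$ to the right of $s_l$. For $q\ge2$ it is the first seed of the next copy, and for $q=1$ it is the right endpoint of $J_l$. In both cases
$$
\tfrac18|J_l|\le b_l-s_l\le\tfrac12|J_l|,\qquad s_{l+1}-s_l=\tfrac34|J_l|,
$$
and $K_q$ misses the open left half of $J_l$. Two applications of Lemma 5.3(3) give
$$
\lambda_q(\{b_l\})\ge\tfrac14\lambda_{q+1}(\{s_l\}),\qquad\lambda_{q+1}(\{s_{l+1}\})\ge\tfrac1{12}\lambda_q(\{b_l\}).
$$

The seeds of the copies of $L_1$ are indexed by addresses $(l_1,\dots,l_k)$ of nonnegative integers, one index for each level of the recursion. The first seed of $L_k$ is an atom of $\lambda_{k+1}$, by Lemma 5.3. Iterating the two inequalities shows that the seed with address $(l_1,\dots,l_k)$ carries an atom of size at least $c\,48^{-(l_1+\dots+l_k)}$.

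By Lemma 5.2, for small $\varepsilon$ there are at least $c\,(\log(1/\varepsilon))^k$ points with $\alpha\ge\varepsilon$. The example embeds in $\mathbb R^n$ for every $n\ge2$. This completes the proof of Theorem C. ∎
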